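\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{ex}[thm]{Example}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\tfib}{tfib}
\DeclareMathOperator{\hofib}{hofib}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\hocolim}{hocolim}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\alk}{alk}
\DeclareMathOperator{\Indet}{Indet}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\K{\mathsf K}
\def\kk{\Bbbk}
\def\PP{\mathcal P}
\def\NN{\mathcal N}
\def\CC{\mathcal C}
\def\HH{\mathcal H}

\begin{document}

\title{Linking invariants and the Taylor tower of link maps}
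\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,\dots,P_r$ be compact polyhedra of dimensions $p_i\le p$ and let $M$ be a PL manifold of dimension $m\ge4$. A link map is a collection of maps $P_i\to M$ with disjoint images. The affine linking invariant $\alk$ of Chernov and Rudyak comes from the second stage $T_2$ of the Taylor tower of the space of link maps.

We prove that this tower converges whenever $p\le m-3$, for every $M$ and every $r$. The map to the $k$th stage is $(k(m-p-2)+1-p)$--connected. For two components the map to $T_2$ is $(3m-2p_1-2p_2-4)$--connected.

As an application we classify two-component link maps of the linking dimension, with components of dimension at least two, by a refinement of $\alk$. If $M$ is simply connected, then $\alk$ itself is a complete invariant.
\end{abstract}

\maketitle

\section{Introduction}

Below, $M$ is a PL (for example, smooth) manifold without boundary, of dimension $m\ge4$. It need not be compact, connected or orientable. The letter $P$ stands for a compact polyhedron with a decomposition $P=P_1\sqcup\dots\sqcup P_r$, and the points of $P_i$ are said to have \emph{colour} $i$. We put $p_i=\dim P_i$ and $p=\dim P$. A \emph{link map} is a continuous map $P\to M$ under which points of different colours have different images. Link maps form an open subset $L(P;M)$ of $\Map(P,M)$. An equivalence means a weak homotopy equivalence.

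For two closed oriented manifolds with $p_1+p_2+1=m$, Chernov and Rudyak \cite[Theorem 3.9]{CR} constructed the affine linking invariant $\alk$ and showed that it is universal among link homotopy invariants of order at most one. Koschorke \cite{Ko}, Klein and Williams \cite{KW} and Munson \cite{Mu1} defined related invariants without the condition on dimensions. Munson placed them at the second stage of the Taylor tower
$$
L(P;M)\to T_\infty L(P;M)\to\dots\to T_2L(P;M)\to T_1L(P;M)=\Map(P,M)
$$
of Weiss \cite{We}. The stages of this tower are built from $P$ and from spaces of finite configurations in $M$. The later stages contain generalizations of Milnor's invariants, see \cite{Mu2,MV} and also \cite{KW3}.

It has been known only in limited ranges how much of $L(P;M)$ these invariants see. Habegger and Kaiser \cite{HK} classified link maps of two spheres in a sphere; there the generalized linking number is complete for $2p_1+2p_2\le3m-5$. For two components in an arbitrary manifold, Goodwillie and Munson \cite{GM} proved that the generalized linking number map is $(2(m-p_1-p_2)-3)$--connected. This bound is vacuous in the linking dimension and above it. Munson \cite[Section 1]{Mu2} asked under what conditions, if any, the tower converges to the space of link maps.

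Our goal is to show that it always converges in codimension at least three:
$$
L(P;M)\xrightarrow{\ \simeq\ }T_\infty L(P;M)\qquad\text{if }p\le m-3.
$$
Thus the tower determines the link homotopy classes, and the whole homotopy type of the space of link maps. Under the same hypothesis we obtain the following.

(1)\quad The map $L(P;M)\to T_kL(P;M)$ is $(k(m-p-2)+1-p)$--connected. This is the estimate that Goodwillie, Klein and Weiss \cite{GK,GW} proved for embeddings.

(2)\quad For two components the map to $T_2$ is $(3m-2p_1-2p_2-4)$--connected. So the Habegger--Kaiser range holds for all sources, for all targets, and in families. This also improves the Goodwillie--Munson bound, see Corollary~\ref{gm}.

(3)\quad In the setting of \cite{CR}, link homotopy classes are the orbits of an affine action on a free abelian group, and $\alk$ is a quotient of this classification. It is complete for simply connected $M$, but not in general.

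The proof for embeddings rests on isotopy extension, which fails for link maps, and we do not use the theorem for embeddings. We argue instead by induction on $m$. Choose height functions on $P$ and $M$. The link maps that preserve height form a finite homotopy limit of spaces of link maps in dimension $m-1$. A general link map can be made to preserve height unless a certain over-under relation has a cycle, and the maps with a cycle form a discriminant of codimension at least two. We then estimate the homology of this discriminant.

Several ingredients have predecessors. Straightening by means of an over-under relation is the idea of sunny collapsing, used for families of concordances by Goodwillie \cite{Go1} and for link maps by Melikhov \cite{Me}; compare also the order criterion for lifting maps in \cite{Gor}. The treatment of discriminants is a variant of Vassiliev's method \cite{Va}, and the first stratum of the discriminant of link maps was studied in \cite{GM}. The induction on cells is that of \cite{GW}. Nothing is claimed here in codimension two.

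Section~\ref{tower} defines the tower and states the main theorem. Section~\ref{disc} contains the estimate for discriminants. It is applied in Section~\ref{presc} to link maps with prescribed values, and in Section~\ref{level} to link maps that preserve height. The main theorem is proved in Section~\ref{proof}. Section~\ref{rel} returns to linking numbers.

\section{The Taylor tower of link maps}\label{tower}

A map is \emph{$c$--connected} if its homotopy fibers are $(c-1)$--connected. A chain complex is \emph{$c$--connective} if its homology vanishes in degrees less than the real number $c$. We write $C_*$ for integral singular chains and $\PP X\to X$ for the path fibration of a based space.

A \emph{$d$--cube} $X$ consists of spaces $X_I$, $I\subset\{1,\dots,d\}$, and compatible maps $X_I\to X_J$ for $I\subset J$. Put $X^\partial=\holim_{I\ne\emptyset}X_I$. The cube is \emph{$c$--cartesian} if $X_\emptyset\to X^\partial$ is $c$--connected; \emph{$c$--cocartesian} is the dual notion. A \emph{front face} is a face containing the initial vertex, and a \emph{back face} is one containing the terminal vertex. A map of $d$--cubes $X\to Y$ is a $c$--cartesian $(d+1)$--cube if and only if the cubes of homotopy fibers over all points of $Y_\emptyset$ are $c$--cartesian \cite[1.18]{Go2}.

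The total homotopy fiber of a cube of chain complexes is denoted by $\tfib$. If a $d$--cube $X$ is $c$--cocartesian, then $\tfib C_*X$ is $(c-d+1)$--connective. The converse holds if all $X_I$ are simply connected.

\begin{thm}[{Goodwillie \cite[2.5, 2.6]{Go2}}]\label{BM}
Let $X$ be a $d$--cube, let $c(T)$ be a nondecreasing function of the nonempty subsets $T\subset\{1,\dots,d\}$, and let $c$ be the minimum of $\sum c(T_j)$ over all partitions $\{T_j\}$ of $\{1,\dots,d\}$.
\begin{enumerate}
\item[(a)] If the front face with directions $T$ is $c(T)$--cocartesian for each $T$, then $X$ is $(c-d+1)$--cartesian.
\item[(b)] If the back face with directions $T$ is $c(T)$--cartesian for each $T$, then $X$ is $(c+d-1)$--cocartesian.
\end{enumerate}
\end{thm}

Composing a link map with a colour-preserving map or homotopy of sources gives link maps. So $L(-;M)$ takes colour-preserving homotopy equivalences to equivalences, and it restricts to a presheaf on the category of finite coloured sets.

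\begin{defn}
Let $P^\bullet$ be the presheaf that assigns to a finite coloured set $S$ the space $P^S$ of colour-preserving maps $S\to P$. Let $P^\bullet_{\le k}$ consist of the maps with at most $k$ values. We define $T_kL(P;M)$ and $T_\infty L(P;M)$ to be the derived spaces of presheaf maps to $L(-;M)$ from $P^\bullet_{\le k}$ and from $P^\bullet$, respectively.
\end{defn}

These are also homotopy functors of $P$. Composition gives a map $L(P;M)\to T_\infty L(P;M)$. It is an equivalence for finite $P$ by the Yoneda lemma.

\begin{thm}\label{main}
Suppose that $p\le m-3$. Then
\begin{enumerate}
\item[(a)] $L(P;M)\to T_\infty L(P;M)$ is an equivalence;
\item[(b)] $L(P;M)\to T_kL(P;M)$ is $(k(m-p-2)+1-p)$--connected for $k\ge1$;
\item[(c)] if $r=2$, then $L(P;M)\to T_2L(P;M)$ is $(3m-2p_1-2p_2-4)$--connected.
\end{enumerate}
\end{thm}

The proof is completed in Section~\ref{proof}.

\subsection{Cells}\label{cells}
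Triangulate $P$ and order its vertices, so that it becomes a simplicial set. An \emph{$n$--cell of type $S$} is a nondegenerate $n$--simplex of $P^S$ with pairwise distinct components, taken up to relabelling of $S$. If $S$ has $a_i$ points of colour $i$, then $n\le\sum a_ip_i$. Inspection in each simplicial degree shows that $P^\bullet$ is built by attaching, for every cell, a copy of $\Delta^n\times S^\bullet$ along
$$
(\partial\Delta^n\times S^\bullet)\cup\Bigl(\Delta^n\times\bigcup_{S'\subsetneq S}S'^\bullet\Bigr).
$$
The cells with $|S|\le k$ form $P^\bullet_{\le k}$.

Call $I\mapsto L(S\setminus I;M)$ the \emph{cube of $S$}. If it is $c$--cartesian, then attaching an $n$--cell of type $S$ changes the derived mapping space by a $(c-n)$--connected map. In the same way, a map between two target presheaves induces a $c'$--connected map of derived mapping spaces if, for every $n$--cell of type $S$, the resulting $(|S|+1)$--cube is $(c'+n)$--cartesian.

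\subsection{Relation to manifold calculus}\label{weiss}
Let $P$ be a smooth closed manifold. Our formula for $T_kL$ makes sense on open subsets $U\subset P$. For disjoint closed sets $A_0,\dots,A_k\subset U$, the presheaves $(U\setminus A_i)^\bullet_{\le k}$ form an open cover of $U^\bullet_{\le k}$. So $T_kL$ is polynomial of degree at most $k$. It agrees with $L$ on unions of at most $k$ balls, and hence it is the $k$th Taylor approximation by \cite[Theorem 5.1]{We}.

Let $r=2$. If $S$ has at least two points of one colour and at most one of the other, then its cube is cartesian, because $L(S;M)$ is a power of $M$ or a fiber power of a bundle over $M$. The cells of type $(1,1)$ are the simplices of $P_1\times P_2$. So, as in \cite{Mu1}, $T_2L(P;M)$ is the homotopy pullback of
\begin{equation}\label{T2}
\Map(P,M)\to\Map(P_1\times P_2,M^2)\leftarrow\Map(P_1\times P_2,M^2\setminus\Delta).
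\end{equation}

\section{Homology of discriminants}\label{disc}

We allow an \emph{obstacle}: a closed subpolyhedron $C\subset M$, possibly empty. It is regarded as an extra part of the source, with a colour of its own, on which every map is the inclusion. Let $A_1,\dots,A_d$ be disjoint open subsets of $P\sqcup C$ with polyhedral complements, each lying in $P$ or in $C$. Put
\begin{equation}\label{QI}
Q_I=(P\sqcup C)\setminus\bigcup_{i\in I}A_i .
\end{equation}
Let $W_I$ be open sets of maps $Q_I\to M$ that form a cube under restriction, and let $E_I\to W_I$ be a map of cubes consisting of fibrations.

Realize all polyhedra as closed subsets of Euclidean spaces. Let $\kk\subset\R$ be a countable field containing the coordinates of the vertices of all triangulations in use.

\begin{defn}
A \emph{configuration} is a finite subset $\gamma$ of the graph of a map $f$ in some $W_I$, such that each point of $\gamma$ over $C$ has the same image as a point of $\gamma$ over $P$. We say that $f$ \emph{contains} $\gamma$. Let $|\gamma|$ be the number of points of $\gamma$ over $P$, and let $\dim_\kk\gamma$ be the transcendence degree over $\kk$ of the coordinates of its points. Put
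$$\codim\gamma=m|\gamma|-\dim_\kk\gamma .$$
\end{defn}

\begin{lem}\label{gp}
Let $D\subset W_I$ be closed. If every map in $D$ contains a configuration of codimension at least $c$, then $W_I\setminus D\to W_I$ is $(c-1)$--connected.
\end{lem}

\begin{proof}
Let $X$ be a compact polyhedron of dimension less than $c$. It suffices to approximate any family $f_\xi$, $\xi\in X$, by one that contains no such configuration. Record a configuration by its points $(x_i,z_i)_{i\le e}$ over $P$. These tuples are covered by countably many compact semialgebraic sets $Z$ of dimension at most $me-c$, on each of which the $x_i$ range over disjoint sets and each $z_i$ stays in a PL chart. Avoiding one $Z$ is an open condition, so by Baire's theorem we need only see that it is dense. Make the family PL, and translate it near the range of $x_i$ by a small vector $v_i$ in the $i$th chart, using a cut-off. The bad $(v_i)\in\R^{me}$ have the form $(z_i-f_\xi(x_i))_i$, and they lie in a set of dimension at most $\dim X+\dim Z<me$.
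\end{proof}

A family $G$ of configurations is \emph{closed} if its members have a bounded number of points and every configuration that is a Hausdorff limit of members contains a member. Write $E_I\setminus G$ for the part of $E_I$ over the maps that contain no member of $G$. For closed $G$ it is open, by compactness of $P$. If $B$ and $B\cup G$ are closed, put
$$
\K(G\mid B)=\tfib_I\,C_*\bigl(E_I\setminus B,\ E_I\setminus(B\cup G)\bigr),\qquad \K(G)=\K(G\mid\emptyset).
$$
Let $G\vee G'$ be the family of configurations $g\cup g'$ with $g\in G$ and $g'\in G'$. The sequence of a triple, the Mayer--Vietoris sequence and excision give exact triangles
\begin{gather}
\K(G'\mid B\cup G)\to\K(G\cup G'\mid B)\to\K(G\mid B),\label{t1}\\
\K(G\cup G'\mid B)\to\K(G\mid B)\oplus\K(G'\mid B)\to\K(G\vee G'\mid B),\label{t2}\\
\K(G\mid B)\to\K(G)\to\K(G\vee B).\label{t3}
\end{gather}

The next theorem reduces the study of $\K(G)$ to single configurations.

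\begin{thm}\label{vas}
Let $\CC$ be a class of configurations with $\CC\vee\CC\subset\CC$. Let $\rho\colon\CC\to[0,\infty)$ satisfy $\rho(\gamma')\ge\rho(\gamma)+1$ for $\gamma\subsetneq\gamma'$, and suppose that $\codim\gamma-\rho(\gamma)\to\infty$ as $|\gamma|\to\infty$. Let $G\subset\CC$ be closed. Suppose that $\K(\gamma)$ is connective to degree
\begin{equation}\label{bound}
\kappa+\dim_\kk\gamma+\rho(\gamma)-\rho(g)
\end{equation}
whenever $g\in G$ and $g\subset\gamma\in\CC$. Then $\K(G)$ is $\kappa$--connective.
\end{thm}

\begin{proof}
Choose $\ell$ such that \eqref{bound} is at most $m|\gamma|-d$ whenever $\gamma$ has at least $\ell$ points. We now let $G$, $\kk$ and $\kappa$ vary. Call $(G,\kk,\kappa)$ \emph{adequate} if this inequality and the hypothesis on $\K(\gamma)$ both hold for all $g\in G$ and $g\subset\gamma\in\CC$. Adequacy passes to subfamilies, and there are two ways to raise $\kappa$.
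\begin{enumerate}
\item[(i)] If every member of $G'\subset\CC$ properly contains a member of $G$, then $(G',\kk,\kappa+1)$ is adequate.
\item[(ii)] If $b$ is transcendental over $\kk$ and lies in the field generated by the coordinates of each $g\in G$, then $(G,\kk(b),\kappa+1)$ is adequate.
\end{enumerate}

We claim that for an adequate triple $\K(G\mid B)$ is $\kappa$--connective for every $B\subset\CC$ for which it is defined. We use downward induction on a lower bound $e$ for the number of points of members of $G$. If $e\ge\ell$, all members have codimension at least $\kappa+d$. The claim then follows from Lemma~\ref{gp}, since $\tfib$ lowers connectivity by at most $d$.

Let $e<\ell$. The members of $G$ with exactly $e$ points, together with $B$, form a closed family. By \eqref{t1} we may assume that $G$ has no other members. Choose finitely many symmetric polynomials with rational coefficients that separate $e$--point sets. We use a second induction, on the number of these that are not constant on $G$.

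If all are constant, then $G$ has at most one member $g$. If $g$ contains a member of $B$, then $\K(g\mid B)=0$. Otherwise $\K(g\vee B)$ is $(\kappa+1)$--connective by (i) and the first induction, while $\K(g)$ is $\kappa$--connective. Now apply \eqref{t3}.

Suppose that one of the polynomials, $s$, is not constant. For a closed interval $J\subset[-\infty,\infty]$ let $G_J=\{g\in G: s(g)\in J\}$. Then $B\cup G_J$ is closed. Cut $J$ into $J'$ and $J''$ at a number $b$ transcendental over $\kk$. The family $G_{J'}\vee G_{J''}$ consists of $G_{\{b\}}$ and of configurations that properly contain members of $G$. By (i), (ii), \eqref{t1} and the two inductions, $\K(G_{J'}\vee G_{J''}\mid B)$ is $(\kappa+1)$--connective. So by \eqref{t2} a nonzero class of degree less than $\kappa$ in $\K(G_J\mid B)$ stays nonzero for $J'$ or for $J''$.

Starting from such a class in $\K(G\mid B)$, we find nested intervals $J_n$, shrinking to a point $t$, on which it is nonzero. The open sets $E_I\setminus(B\cup G_{J_n})$ increase to $E_I\setminus(B\cup G_{\{t\}})$. Hence the class is nonzero in $\K(G_{\{t\}}\mid B)$. This contradicts the second induction.
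\end{proof}

A \emph{collision} is a configuration of two points with different colours and the same image. For configurations obtained by adjoining collisions we shall use
\begin{equation}\label{rho}
\rho(\gamma)=(\text{number of points of }\gamma)-(\text{number of their images}).
\end{equation}
It increases by at least one whenever a collision not contained in $\gamma$ is adjoined.

\section{Link maps with prescribed values}\label{presc}

In this section $\dim(P\sqcup C)\le m-3$, and $w_i=m-2-\dim A_i\ge1$. Let $L_I$ be the space of link maps on $Q_I$. Choose a base point in $L_\emptyset$, and write $\K_L$ for the complexes of Section~\ref{disc} with $W_I=L_I$ and $E_I=\PP L_I$.

A configuration \emph{touches} $i$ if it has a point over $A_i$, or if $A_i\subset C$ contains the image of one of its points over $P$.

\begin{prop}\label{P}
If $\gamma$ touches no index, then $\K_L(\gamma)$ is $(m|\gamma|+\sum_iw_i)$--connective.
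\end{prop}

The proof of this proposition and of its corollary use the same construction.

\begin{con}\label{free}
Enlarge $P$ to $P^+$ in one of two ways:
\begin{enumerate}
\item[(i)] attach intervals (\emph{whiskers}) by one end at finitely many points outside the $A_i$;
\item[(ii)] add one isolated coloured point.
\end{enumerate}
Call the points of $P^+\setminus P$ \emph{free}. Let $W_I$ consist of the maps on the enlarged $Q_I$ whose restriction to $Q_I$ is a link map. Put $E_I=W_I\times_{L_I}\PP L_I$ in case (i) and $E_I=\PP L_I\times\PP M$ in case (ii). The family $B$ of collisions is closed, and every collision has a free point.

Let $\delta$ be a configuration, $\delta_P$ its part over $P$, and $T$ its set of free points. The fibrations $E_I\to\PP L_I\times M^T$ are pulled back from the terminal vertex, where $\PP L_I$ is contractible. So $E_I$ is fiber homotopy equivalent to $\PP L_I\times E'$, naturally in $I$, for one fibration $E'\to M^T$.

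If $\delta$ has a point over $A_i$, the terms of $\K(\delta)$ with $i\in I$ vanish. If $\delta_P$ has an image in $A_i\subset C$, those with $i\notin I$ vanish. Let $t(\delta)$ be the number of indices of the latter kind. By the K\"unneth formula, $\K(\delta)$ is zero or
\begin{equation}\label{kun}
\K(\delta)\simeq\Sigma^{-t(\delta)}\K'_L(\delta_P)\otimes K.
\end{equation}
Here $\K'_L$ belongs to a face whose directions are the untouched indices, and $K$ is $m|T|$--connective.

We need a lower bound for
$$\epsilon(\delta)=\codim\delta-\rho(\delta)-t(\delta),$$
with $\rho$ as in \eqref{rho}. Put $w(x)=w_i$ for $x\in A_i$ and $w(x)=1$ for all other points. Then $x$ has transcendence degree at most $m-2-w(x)$. Let $z$ be the image of a collision in $\delta$, and let $x_0,\dots,x_n$ be the points of $\delta$ with image $z$, where $x_0$ is free. If $z\in C$, include the point $z$ of $C$ in this list whether or not it belongs to $\delta$.

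In all cases these points contribute at most $n$ to $\rho+t$. They contribute at least $mn-\nu-\sum_{j\ge1}(m-2-w(x_j))$ to the codimension, where $\nu=1$ in case (i) and $\nu=0$ in case (ii). So their contribution to $\epsilon(\delta)$ is at least
\begin{equation}\label{gain}
n-\nu+\sum_{j=1}^nw(x_j).
\end{equation}
\end{con}

\begin{proof}[Proof of Proposition~\ref{P}]
We show by induction on $j$ that $\K_L(\gamma)$ is connective to degree $m|\gamma|+\min(j,\sum w_i)$, for all cubes of dimension at most $d$ and all $\gamma$. Lemma~\ref{gp} gives this for $j=-d$, and also for cubes of dimension zero.

For the inductive step, attach a whisker at each point of $\gamma$. Let $\gamma^+$ prescribe the same images at the tips of the whiskers, and adjoin its coordinates to $\kk$. Collapsing the whiskers is a homotopy equivalence relative to the marked points, so $\K_L(\gamma)\simeq\K(\gamma^+\mid B)$. By \eqref{kun}, $\K(\gamma^+)$ is the total fiber of a cube of equivalences and therefore vanishes. Thus \eqref{t3} gives
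$$\K_L(\gamma)\simeq\Sigma^{-1}\K(\gamma^+\vee B).$$

Let $\CC$ consist of the unions $\delta$ of $\gamma^+$ with one or more collisions. The images of $\gamma^+$ are not in $C$, and a new point $x$ with one of these images contributes at least $w(x)+1$ to $\epsilon(\delta)$. Together with \eqref{gain}, this gives
$$\epsilon(\delta)\ge m|\gamma|-\rho(\gamma^+)+u,$$
where $u$ is at least $1$, at least half the number of new points, and at least the sum of the $w_i$ over the touched indices. Apply the induction hypothesis to $\K'_L(\delta_P)$ in \eqref{kun}. Since $\rho(g)\ge\rho(\gamma^+)+1$ for $g\in\gamma^+\vee B$, Theorem~\ref{vas} applies with $\kappa=m|\gamma|+1+\min(j+1,\sum w_i)$. This completes the step.
\end{proof}

\begin{cor}\label{finite}
Let $S$ be a nonempty finite coloured set.
\begin{enumerate}
\item[(a)] Let $C_1,\dots,C_n\subset M$ be disjoint closed subpolyhedra of dimension at most two, where $n=0$ if $m=4$, and let $|S|+n\ge2$. The $(|S|+n)$--cube of the spaces $L(S\setminus I;M\setminus\bigcup_{j\notin J}C_j)$ is cartesian to degree
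$$1+(|S|-1)(m-2)+n(m-4).$$
\item[(b)] If $S$ has two points of each of two colours, its cube is $(3m-4)$--cartesian.
\end{enumerate}
\end{cor}

\begin{proof}
(a) Use case (ii) of Construction~\ref{free}. The free point is one point of $S$, and the $A_i$ are the other points and the $C_j$. The space $F_I=E_I\setminus B$ is the homotopy fiber of the inclusion of the space of link maps into $L_I\times M$. We must show that the cube $F$ is $(1+\sum w_i)$--cartesian.

The $F_I$ are simply connected by Lemma~\ref{gp}. Apply Theorem~\ref{vas} to the unions of collisions. By \eqref{kun}, \eqref{gain} and Proposition~\ref{P}, a union with $n'+1$ points satisfies \eqref{bound} with $\kappa=n'+1+\sum w_i$. So $\K(B)\simeq\Sigma\tfib C_*F$ is $(2+\sum w_i)$--connective. The same holds for the front faces, so the one with directions $T$ is $\sum_{i\in T}(w_i+1)$--cocartesian. Theorem~\ref{BM}(a) finishes the proof.

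(b) Let $S=\{x,x',y,y'\}$ with $x$ free. Evaluation at a single point is a fibration $L_I\to M$, because $M$ is homogeneous. So if $\delta_P$ is a single point, $\K'_L(\delta_P)$ is the total fiber of a square of equivalences and vanishes. Only $n'=2$ remains, and hence $\tfib C_*F$ is $(3m-4)$--connective. Forgetting $x'$ is an equivalence on $F_I$ unless both $y$ and $y'$ are present. The cube therefore reduces to one map of simply connected spaces, and that map is $(3m-4)$--connected.
\end{proof}

\begin{cor}\label{formal}
Suppose that $p\le m-3$.
\begin{enumerate}
\item[(a)] Parts {\rm(b)} and {\rm(c)} of Theorem~\ref{main} hold with $T_\infty L$ in place of $L$.
\item[(b)] For a cube \eqref{QI} with $C=\emptyset$ and $d\ge2$, the cube $T_\infty L(Q_I;M)$ is $(d+3-m)$--cartesian.
\item[(c)] For $m\ge5$ and $C_1,\dots,C_n$ as above, the $n$--cube of the spaces $T_\infty L(P;M\setminus\bigcup_{j\notin J}C_j)$ is $(n-1)$--cocartesian.
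\end{enumerate}
\end{cor}

\begin{proof}
Use Subsection~\ref{cells}. By Corollary~\ref{finite}(a), a cell with $a_i$ points of colour $i$ and $\sum a_i\ge2$ contributes a map of connectivity at least $3-m+\sum a_i(m-2-p_i)$. For two colours, the types with $\min(a_1,a_2)\le1$ contribute nothing after $T_2$ by Subsection~\ref{weiss}, and the type $(2,2)$ gains one by Corollary~\ref{finite}(b). This proves (a).

In (b), the homotopy limit of the punctured cube is the derived space of maps out of $\bigcup_iQ_{\{i\}}^\bullet$. The remaining cells of $P^\bullet$ have $|S|\ge d$.

In (c), the bound of Corollary~\ref{finite}(a) is at least $|S|(m-3)$ when $n\ge1$. So all faces of positive dimension are $0$--cartesian, and Theorem~\ref{BM}(b) applies.
\end{proof}

\section{Link maps that preserve height}\label{level}

In this section $m\ge5$ and $q=m-3$.

\begin{con}\label{flow}
Triangulate $M$ by the barycentric subdivision of a PL triangulation. Let $P$ be a subcomplex of the barycentric subdivision of a complex of dimension at most $q$. The \emph{index} of a vertex is the dimension of the simplex of which it is the barycenter.

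In either complex write a point as $u=\sum u_iv_i$, where $v_i$ has index $i$. Let $\alpha(u)$ and $\omega(u)$ be the least and the greatest $i$ with $u_i\ne0$. The positive real numbers act by
$$\theta\cdot u=\sum\theta^iu_iv_i\Big/\sum\theta^iu_i.$$
The fixed points are the vertices. Every other orbit runs inside an open simplex of dimension at most $\omega-\alpha$, from $v_\alpha$ to $v_\omega$. Put
$$M'=\{z\in M:\omega(z)\ge3,\ \alpha(z)\le m-3\}.$$
This is the complement of a two-dimensional subcomplex.

Define a \emph{height} $h$ on both complexes, linear on simplices. A vertex of $M$ of index $j$ has height $j$. A vertex of $P$ of index $i$ has height $h_i$, where
$$h_0=\tfrac94,\qquad h_i=i+\tfrac32\quad(0<i<q),\qquad h_q=m-\tfrac94.$$
Height increases strictly along nonconstant orbits. The elements of
$$\Lambda=\{h_0,\dots,h_q\}\cup\{3,\dots,m-3\}$$
are called \emph{levels}. Replacing each $h_i$ by $i+\frac32$ does not change their order.

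For $2<t<m-2$, let $N_t\subset M'$ be the set of points of height $t$ other than vertices. It is a PL manifold of dimension $m-1$. Let $P(t)$ be the set of points of $P$ of height $t$; its dimension is at most $m-4$. Let $\Lev(P)\subset L(P;M')$ consist of the link maps that send $P(t)$ to $N_t$ for all $t$.
\end{con}

Let $a(u)\le b(u)$ be the heights of the ends of the orbit of $u$, and put $a(\lambda)=b(\lambda)=\lambda$ for a level $\lambda$. On $P\sqcup\Lambda$ and on $M'\sqcup\Lambda$ write $u\preceq u'$ if
$$u'=\theta\cdot u\text{ with }\theta\ge1,\qquad\text{or}\qquad b(u)\le a(u').$$
This relation is transitive. It is also closed. Indeed, $a$ is upper and $b$ is lower semicontinuous; and if $u_n\to u$ and $\theta_n\cdot u_n\to u'$ with $\theta_n\to\infty$, the formula for the action gives $\alpha(u')\ge\omega(u)$.

Let $\HH$ be the convex set of continuous functions $\eta$ on $P$ that agree with $h$ at the vertices and increase strictly along nonconstant orbits. We shall slide a point along the closure of its orbit to the point where $h$, or some $\eta\in\HH$, has a given value. Sliding is continuous in all variables. For a limit of slid points has the required value, is comparable with the limit of the original points, and lies in a common simplex with it; these properties determine it.

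\begin{lem}\label{zigzag}
The space $\Lev(P)$ is the homotopy limit of a finite zigzag of spaces $L(P(t);N_t)$, naturally for subcomplexes of $P$. Each inclusion $N_t\to M$ is injective on fundamental groups.
\end{lem}

\begin{proof}
Let $t<t'$ be consecutive levels and let $t<s<t'$. Sliding identifies the part of $P$ over $[t,t']$ with the double mapping cylinder of $P(t)\leftarrow P(s)\to P(t')$. It identifies $\bigcup_{t\le\tau\le t'}N_\tau$ with an open subset of $N_s\times[t,t']$ that contains $N_s\times(t,t')$. So a height-preserving link map over $[t,t']$ consists of elements of $L(P(t);N_t)$ and $L(P(t');N_{t'})$ and a path between their images in $L(P(s);N_s)$. This proves the first claim.

The union of the orbits through $N_t$ is homeomorphic to $N_t\times\R$. Its complement in $M$ is $\{\omega\le t\}\cup\{\alpha\ge t\}$, which has dimension at most $m-3$. This proves the second.
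\end{proof}

\begin{defn}
Consider a subset of the graph of a link map $f\colon P\to M'$. Its \emph{nodes} are its points $(x,z)$ and the levels. The levels share a new colour, and both coordinates of a level are the level itself. There are two kinds of steps from a node $(x,z)$ to a node $(x',z')$:
\begin{itemize}
\item a \emph{source step}, if $x\preceq x'$;
\item a \emph{target step}, if $z\preceq z'$ and the two nodes have different colours.
\end{itemize}
A \emph{walk} is a finite sequence of consecutive steps. A configuration is \emph{bad} if it carries a closed walk that contains a target step.
\end{defn}

A step between two points that is not along an orbit can be replaced by two steps of the same kind through a level.

\begin{lem}\label{straight}
There is an open set $Y\subset L(P;M')$, compatible with restriction to subcomplexes, with the following properties.
\begin{enumerate}
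\item[(a)] $Y$ contains $\Lev(P)$, and the inclusion is an equivalence.
\item[(b)] No map in $Y$ contains a bad configuration.
\item[(c)] If the number of target steps in walks on the graph of $f$ is bounded, then $f\in Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend each $\eta\in\HH$ to the levels by $\eta(\lambda)=\lambda$. It does not decrease along source steps. Call $\eta$ \emph{admissible} for $f$ if it increases strictly along all target steps, and let $Y$ be the set of maps that have an admissible function. Then (b) is clear.

Equivalently, $\eta$ is admissible if $a(f(x))<\eta(x)<b(f(x))$ for all $x$ and the maps $f_s$, $0\le s\le1$, are link maps, where $f_s$ slides $f(x)$ to the height $(1-s)h(f(x))+s\eta(x)$. Hence the admissible pairs form an open subset of $L(P;M')\times\HH$. Its fibers over $Y$ are convex. So $Y$ is open, and the projection to $Y$ is a homotopy equivalence by a partition of unity.

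The homotopy $(f_s,\eta)$ retracts the space of admissible pairs onto those with $hf=\eta$. For such a pair, let $\psi_s$ slide $x\in P$ to the point where $\eta$ equals $(1-s)\eta(x)+sh(x)$. Then $f\psi_s$ retracts this space onto $\Lev(P)$. This proves (a).

Under the hypothesis of (c), the existence of a walk from one node to another is a finite union of composites of closed relations. So it is a closed preorder on the compact space $P\sqcup\Lambda$. By Nachbin's separation theorem \cite{Na}, any strict inequality in such a preorder is witnessed by a continuous nondecreasing function. Countably many such functions witness all strict inequalities, and so does a weighted sum $\eta$ of them.

No closed walk contains a target step. Hence target steps are strict, and so are source steps that raise $h$. Each vertex of $P$ is equivalent to its level. After composition with an increasing homeomorphism of $\R$, the function $\eta$ fixes the levels and is admissible.
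\end{proof}

We now count dimensions. For a configuration $\gamma$ put
$$c(\gamma)=m|\gamma|-\sum_O\bigl(\omega(O)-\alpha(O)+n_O-1\bigr).$$
Here $O$ runs over the nonconstant orbits in $P$ and in $M$ that $\gamma$ meets, and $n_O$ is the number of points of $\gamma$ with a coordinate on $O$. The first point on an orbit has transcendence degree at most $\omega-\alpha$, and every further one adds at most $1$. So $c(\gamma)\le\codim\gamma$.

When a point $(x,z)$ is added to a configuration, $c$ increases by at least
\begin{equation}\label{inc}
\begin{array}{ll}
m-(\omega-\alpha)(x)-(\omega-\alpha)(z)\ge-q&\text{in any case,}\\
m-1-(\omega-\alpha)(z)\ge-1&\text{if the orbit of $x$ is already met,}\\
m-1-(\omega-\alpha)(x)\ge2&\text{if the orbit of $z$ is already met,}\\
m-2\ge3&\text{if both are already met.}
\end{array}
\end{equation}
Accordingly, give the \emph{value} $-1$ to a source step along an orbit and the value $2$ to a target step along an orbit. Consider a path of $n\ge1$ such steps with no two source steps adjacent. Let $\mu\in\{0,1,2\}$ be the number of its ends at which there is a target step. Its value is at least
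\begin{equation}\label{path}
\tfrac n2+\tfrac32(\mu-1).
\end{equation}

\begin{lem}\label{ear}
Let $\beta$ be a minimal bad configuration, let $\gamma\cup\beta$ be a configuration, and let $n=|\beta\setminus\gamma|>0$. Then $c(\gamma\cup\beta)\ge c(\gamma)+1+n/4$.
\end{lem}

\begin{proof}
Among the closed walks on $\beta$ that contain a target step and whose steps between points are along orbits, choose a shortest one. It visits every point of $\beta$, by minimality, and it repeats no node. It has the following further properties.

\begin{enumerate}
\item[(i)] It visits at most one level. Otherwise the levels cut it into pieces. Some piece with a target step runs from $\lambda$ to $\lambda'\le\lambda$, and we can close that piece by replacing $\lambda'$ with $\lambda$.
\item[(ii)] No two source steps meet at a point, since they could be merged.
\item[(iii)] If a step at the level meets a step between two points, the two have different kinds. Otherwise their common point could be omitted.
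\item[(iv)] If a source step enters the level from a point with $\omega(x)=q$, then $\beta$ has two points. Indeed, the level is $h_q$, so the first step from it is a source step and the second is a target step to a point. From there a source step returns to $h_q$. The same holds if a source step leaves the level for a point with $\alpha(x)=0$.
\end{enumerate}

\textbf{Case 1}\quad Suppose that $\beta$ meets $\gamma$. The new points form runs along the walk. We show that a run of $j$ points raises $c$ by at least $1+j/2$.

Take a run between two old points. If all of its $j+1$ steps are target steps, it raises $c$ by at least $2j$. Otherwise choose a source step in it, and add the points from both sides toward that step. Each nonempty side ends with a target step, so the total value is at least $j/2$. Both orbits of the last point are already met, which gains one more unit.

Take a run from an old point to the level; the opposite direction is symmetric. Let $(x,z)$ be its last point. If the step to the level is a target step, then $\omega(z)\le m-3$, and by (iii) the point was reached by a source step. This gains $3$ in \eqref{inc}, for a total of at least $j/2+3/2$. If the step to the level is a source step, the value is at least $j/2$. We gain $1$ unless $\omega(x)=q$. In that case (iv) gives $j=1$, and the value is $2$.

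\textbf{Case 2}\quad Suppose that all points are new and the walk has no level. Target steps raise the height of the image, so there is a source step. Remove it and add the points along the remaining path, which has target steps at both ends. The first point contributes at least $-q$, and the last contributes at least $q+1$ in place of $2$. By \eqref{path} the total is at least $n/2$, which suffices for $n\ge4$. For $n=3$ the total is at least $3$. The case $n=2$ is impossible, since source steps along orbits preserve colour.

\textbf{Case 3}\quad Suppose that all points are new and the walk is $\lambda,(x_1,z_1),\dots,(x_n,z_n),\lambda$. Put $\sigma=\alpha(x_1)+\frac32$ if the first step is a source step, and $\sigma=\alpha(z_1)$ otherwise. Put $\tau=\omega(x_n)+\frac32$ if the last step is a source step, and $\tau=\omega(z_n)$ otherwise. The order of the levels gives $\sigma\ge\tau$.

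Add the points in order. By (iii), the number $\mu$ in \eqref{path} is the number of source steps at the level. The first point contributes at least $-q+\alpha(x_1)$ and at least $-q+\alpha(z_1)$. The last point gains $q-\omega(x_n)$ or $m-\omega(z_n)$, according to the kind of the last step. The total is at least
$$-q+\tfrac{n-1}2-\tfrac32+\sigma+m-\tau\ge1+\tfrac n2.$$
For $n=1$ the same bound follows from the first line of \eqref{inc}, since at most one of the two steps is a source step.
\end{proof}

\begin{prop}\label{slice}
Let $Q_I$ be a cube \eqref{QI} of subcomplexes of $P$, with $C=\emptyset$ and $d\ge1$. Choose a base point in $L(P;M')$, and let $\Phi_I$ be the homotopy fiber of $\Lev(Q_I)\to L(Q_I;M')$. Then the $\Phi_I$ are connected and $\tfib C_*\Phi$ is $(d/4)$--connective.
\end{prop}

\begin{proof}
Let $G_\ell$ be the family of minimal bad configurations with at most $\ell$ points. It is closed, because $\preceq$ is closed. Let $Y_\ell\supset Y$ be the set of link maps that contain no member of $G_\ell$.

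We first show that the connectivity of $Y\to Y_\ell$ tends to infinity with $\ell$. Let $f\in Y_\ell\setminus Y$ and let $2n+2\le\ell$. By Lemma~\ref{straight}(c) there is a walk on its graph with $n$ target steps. Merge adjacent source steps, omit stationary ones, and replace the steps between points that are not along orbits by steps through levels. The walk now has at most $\ell$ points, so no node recurs with a target step in between. It therefore contains a path of distinct points, without levels, that has at least $n/(|\Lambda|+1)-2$ target steps. By \eqref{inc} and \eqref{path} the codimension of this configuration tends to infinity with $n$. Now use Lemma~\ref{gp}.

By Lemma~\ref{straight}(a) we may thus replace $\Lev$ with $Y_\ell$ for large $\ell$. Bad configurations have codimension at least two by Lemma~\ref{ear}, so the $\Phi_I$ are connected.

Apply Theorem~\ref{vas} to the class of unions of minimal bad configurations, with $\rho(\gamma)=c(\gamma)-|\gamma|/4$. Lemma~\ref{ear} gives the required growth of $\rho$, and $\rho\ge1$ on $G_\ell$. Also $\codim\gamma-\rho(\gamma)\ge|\gamma|/4$. At most $|\gamma|$ indices are touched by $\gamma$, and $\K_L(\gamma)$ is computed on the front face of the untouched indices. By Proposition~\ref{P} it is connective to degree $m|\gamma|+\max(0,d-|\gamma|)$. So \eqref{bound} holds with $\kappa=1+d/4$. Finally, $\K_L(G_\ell)$ is the suspension of the total fiber in question.
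\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

The spaces $\Phi_I$ need not be simply connected, so Theorem~\ref{BM}(a) does not apply to them directly. The next three lemmas deal with fundamental groups.

\begin{lem}\label{crit}
Let $\Phi$ be a $d$--cube of connected spaces. Suppose that every back face $X$, of dimension $e\ge1$, has the following properties:
\begin{enumerate}
\item[(a)] $\tfib C_*X$ is $(e/4)$--connective;
\item[(b)] the fundamental groups of $X^\partial$ are nilpotent;
\item[(c)] if $e<d$, then $X$ is $(e-m)$--cartesian.
\end{enumerate}
Then $\Phi$ is $1$--cartesian, and the mapping cone of $C_*\Phi_\emptyset\to C_*\Phi^\partial$ is $d/(m+1)$--connective.
\end{lem}

\begin{proof}
By induction on $d$ the proper back faces are $1$--cartesian. So $\Phi^\partial$ is connected. For $d=1$ the cone is $2$--connective by (a).

For $d\ge2$, replace $\Phi_\emptyset$ by $\Phi^\partial$ to obtain a cartesian cube $\overline\Phi$. A proper back face of dimension $e$ is cartesian to degree $\max(1,e-m)\ge e/(m+1)$. By Theorem~\ref{BM}(b), $\tfib C_*\overline\Phi$ is connective to degree $\max(2,d/(m+1))$. The cone in question is the cone of $\tfib C_*\Phi\to\tfib C_*\overline\Phi$, so by (a) it has the same connectivity.

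In particular $\Phi_\emptyset\to\Phi^\partial$ is onto on $H_1$. A subgroup of a nilpotent group that maps onto the abelianization is the whole group. So the map is onto on $\pi_1$.
\end{proof}

Call a subgroup of $\pi_1X$ \emph{unipotent} if it is nilpotent and acts nilpotently on every $\pi_jX$, $j\ge2$. A connected space is nilpotent if its whole fundamental group is unipotent.

\begin{lem}\label{uni}
\begin{enumerate}
\item[(a)] A subgroup of the fundamental group of a finite homotopy limit is unipotent if its images in all the terms are unipotent.
\item[(b)] Suppose that Theorem~\ref{main} holds for $P$ and $M$. The loops in $L(P;M)$ along which every point of $P$ traces a contractible loop in $M$ form a unipotent subgroup.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to prove (a) for a homotopy pullback $X$ of $X_1\to X_0\leftarrow X_2$. There it follows from the $\pi_1X$--equivariant exact sequences $\pi_{j+1}X_0\to\pi_jX\to\pi_jX_1\times\pi_jX_2$.

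By Subsection~\ref{cells}, $T_kL(P;M)$ is a finite homotopy limit of spaces $L(S;M)$, to which $L(P;M)$ maps by evaluation. We have $\pi_1L(S;M)=\pi_1(M^S)$ by general position, so the subgroup in (b) maps trivially to each term. Apply (a) and let $k$ tend to infinity.
\end{proof}

\begin{lem}\label{four}
Let $m=4$ and $P=Q\sqcup R$, where $\dim P\le1$ and $Q$ is the part of one colour. Every homotopy fiber $\Phi$ of $L(P;M)\to\Map(Q,M)\times L(R;M)$ is connected and nilpotent.
\end{lem}

\begin{proof}
Connectedness follows from Lemma~\ref{gp}. Give $M$ a smooth structure. By transversality we may restrict to maps $g\colon R\to M$ that are smooth on the edges and have a \emph{simple point} inside each edge, that is, an immersive point $y$ with $g^{-1}g(y)=\{y\}$. The other smooth maps have infinite codimension.

A point of $\Phi$ is then a pair $(g,s)$. Here $g$ comes with a path from the base point, and $s$ lies in the space $\Gamma_g$ of sections of a fibration over $Q$ with fiber $F_g=\hofib(M\setminus g(R)\to M)$. This fiber is simply connected. We take the base map on $Q$ to be constant on the middle third of each edge, so that the fibration is trivial there.

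Let $x$ be a point in such a middle third, and take a map $S^2\to F_g$ based at $s(x)$. Sweeping a short arc next to $x$ once over this sphere gives a loop in $\Gamma_g$. The loop is defined continuously for all sections with the same value at $x$, and it changes them only inside the open arc. Call it a \emph{meridian} if the sphere is a small normal sphere at a simple point, joined to $s(x)$ by a path. The \emph{type} of a meridian consists of the two edges, an orientation, and the homotopy class in $M$ of the path between the edges, all transported to the base point. Every type occurs at every point of $\Phi$.

Suppose that $g$ is an embedding, immersive on edges and with distinct tangent rays at vertices. Then $\pi_1\Gamma_g=H^1(Q;\pi_2F_g)$ is abelian and generated by meridians, whose classes depend only on their types. Generic paths of maps $g$ consist of such embeddings, and isotopy extension transports $\Gamma_g$ along them.

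The space $\Phi$ is the complement of a discriminant of codimension two in a contractible space. So $\pi_1\Phi$ is generated by conjugates of small loops around generic points of the discriminant. Each small loop can be taken in some $\Gamma_g$ with $g$ an embedding, and the conjugating path can be taken generic. Hence $\pi_1\Gamma_g\to\pi_1\Phi$ is onto. It follows that $\pi_1\Phi$ is abelian and generated by meridians. The class of a meridian over an arbitrary $g$ also depends only on its type, as one sees by perturbing $g$ to an embedding.

It remains to show that $\pi_1\Phi$ acts nilpotently on the homology of the universal cover $\widetilde\Phi$; see \cite[Section II.2]{HMR}. Let $t_0,\dots,t_j$ be classes of meridians. We show that $\prod(t_i-1)$ kills $H_j(\widetilde\Phi)$.

A homology class is carried by a compact polyhedron $X$ of dimension $j$, which maps to $\Phi$ by $\xi\mapsto(g_\xi,s_\xi)$. Choose points $x_0,\dots,x_j$ on the appropriate edges, with disjoint closed arcs next to them. Locally on $X$ we can choose continuously a sphere at $x_i$ that gives $t_i$. Since $\dim X=j$, there is an open cover $X_0,\dots,X_j$ in which each $X_i$ is a disjoint union of arbitrarily small sets. So the sphere for $t_i$ can be chosen over all of $X_i$.

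Let $E$ be the space of pairs $(\xi,s)$ with $s\in\Gamma_{g_\xi}$ and $s(x_i)=s_\xi(x_i)$ for all $i$. Its fibers over $X$ are connected, and $X\to\widetilde\Phi$ factors through the induced cover $\widetilde E$. Over $X_i$, the meridian gives a fiber-preserving homotopy of $\widetilde E$ from the identity to $t_i$. By excision, $t_i-1$ kills the homology of the part of $\widetilde E$ over $X_0\cup\dots\cup X_i$ relative to the part over $X_0\cup\dots\cup X_{i-1}$. So the product kills $H_*(\widetilde E)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Corollary~\ref{formal}(a) it suffices to prove (a). We prove it for all $M$ by induction on $m$, then on $\dim P$, and then on the number of top-dimensional simplices of $P$. It holds for $\dim P=0$.

Let $\dim P>0$ and let $d$ be large. In the barycentric subdivision of a fine subdivision of $P$, choose open top-dimensional simplices $A_1,\dots,A_d$ with disjoint closures inside one original open simplex. Form the cube $Q_I$. For $I\ne\emptyset$, the complex $Q_I$ is homotopy equivalent to one with fewer simplices of dimension $\dim P$. So the theorem holds for it.

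By Corollary~\ref{formal}(b), the proper back faces of the cube $L(Q_I;M)$ of dimension $e\ge2$ are therefore $(e+3-m)$--cartesian. The same corollary reduces the theorem for $P$ and $M$ to the following statement:
\begin{equation}\label{goal}
\text{the cube $L(Q_I;M)$ is $c(d)$--cartesian, where $c(d)\to\infty$ as $d\to\infty$.}
\end{equation}

\textbf{Step 1}\quad We prove \eqref{goal} for $m=4$. Write $P=Q\sqcup R$, where $Q$ is the part that has the colour of the $A_i$. Let $W_I=\Map(Q\cap Q_I,M)\times L(R;M)$, a cartesian cube. For any base point in $W_\emptyset$, let $\Phi_I$ be the homotopy fiber of $L(Q_I;M)\to W_I$.

Apply Theorem~\ref{vas} to the unions $\delta$ of collisions, with $E_I=\PP W_I$ and with $\rho$ as in \eqref{rho}. An image shared by $n\ge2$ points contributes at least $2n-3$ to $\codim\delta-\rho(\delta)$. So this difference is at least $|\delta|/2$. Evaluation at finitely many points is a fibration on $\Map(Q\cap Q_I,M)$. Hence $\K(\delta)=0$ unless $\delta$ touches all $d$ indices, and in that case $\K(\delta)$ is $m|\delta|$--connective. It follows that $\tfib C_*\Phi$ is $(d/2)$--connective, and similarly for the back faces.

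By Lemmas~\ref{four} and~\ref{uni}(a), all hypotheses of Lemma~\ref{crit} hold, and $\Phi_\emptyset$ and $\Phi^\partial$ are nilpotent. A map of connected nilpotent spaces whose homological mapping cone is $c$--connective is at least $(c-2)$--connected \cite[I.6.2 and Chapter III]{BK}. This proves \eqref{goal}.

\textbf{Step 2}\quad Let $m\ge5$. We prove \eqref{goal} for every manifold $M'$ as in Construction~\ref{flow}. Write $L_I=L(Q_I;M')$ and $\Lev_I=\Lev(Q_I)$. The theorem holds in dimension $m-1$, and the homotopy limit of a zigzag lowers connectivity by at most one. So by Lemma~\ref{zigzag} and Corollary~\ref{formal}(b), every face of the cube $\Lev$ of dimension $e\ge2$ is $(e+3-m)$--cartesian. This includes the whole cube.

The cube $\Phi$ of Proposition~\ref{slice} thus satisfies (a) and (c) of Lemma~\ref{crit}. To check (b), note that $\pi_1\Phi^\partial$ is a central extension of the kernel of $\pi_1\Lev^\partial\to\pi_1L^\partial$. The space $\Lev^\partial$ is a finite homotopy limit of spaces $L(Q_I(t);N_t)$. Along a loop in the kernel, every point traces a loop that is contractible in $M$, and hence in $N_t$ by Lemma~\ref{zigzag}. So the kernel is nilpotent by Lemma~\ref{uni}. The same argument works for the back faces.

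Lemma~\ref{crit} now applies to each back face, with any base point in its initial vertex. So each back face of the map of cubes $\Lev\to L$ is $1$--cartesian. Lifting one vertex at a time, from the terminal vertex on, we see that $\Lev^\partial\to L^\partial$ is onto on $\pi_0$. Since $\Lev_\emptyset\to\Lev^\partial$ is highly connected, $L_\emptyset\to L^\partial$ is onto on $\pi_0$ as well.

Fix a base point in $L_\emptyset$. Put $\Psi=\hofib(L_\emptyset\to L^\partial)$ and $X=\hofib(\Lev_\emptyset\to L^\partial)$. There is a fibration sequence
$$\Phi_\emptyset\to X\to\Psi$$
in which all fibers are connected, and the map $X\to\Phi^\partial$ is $(d+3-m)$--connected. By Lemma~\ref{crit}, $\Phi_\emptyset\to X$ is $1$--connected, so $\Psi$ is simply connected. If $H_j(\Psi)$ is its first nonzero reduced homology group, the Serre spectral sequence gives $H_j(X,\Phi_\emptyset)\cong H_j(\Psi)$. By Lemma~\ref{crit}, $j\ge\min(d/(m+1),d+2-m)$. This proves \eqref{goal}, and so the theorem holds for $P$ and $M'$.

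\textbf{Step 3}\quad We pass from $M'$ to $M$. Suppose that $L(P;M)\to T_\infty L(P;M)$ is $c$--connected for all $m$--manifolds $M$; this is true for $c=-1$. We show that it is $(c+1)$--connected.

Since $m\ge5$, general position gives $n$ disjoint images $C_1,\dots,C_n$ of the two-dimensional complex $M\setminus M'$ under PL homeomorphisms of $M$. Put $M_J=M\setminus\bigcup_{j\in J}C_j$, and consider the square
$$
\begin{array}{ccc}
\hocolim_{J\ne\emptyset}L(P;M_J)&\longrightarrow&L(P;M)\\
\downarrow&&\downarrow\\
\hocolim_{J\ne\emptyset}T_\infty L(P;M_J)&\longrightarrow&T_\infty L(P;M).
\end{array}
$$
The upper left space is equivalent to the union of the open sets $L(P;M\setminus C_j)$. A map that meets every $C_j$ contains a configuration of codimension at least $n$. So the top arrow is $(n-1)$--connected by Lemma~\ref{gp}. The bottom arrow is $(n-1)$--connected by Corollary~\ref{formal}(c).

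The left arrow is assembled from equivalences for $|J|=1$, by Step 2, and from $c$--connected maps for $|J|\ge2$. The terms with $|J|\ge2$ are attached along the boundaries of simplices of dimension $|J|-1\ge1$. So the left arrow is $(c+1)$--connected. For large $n$ the right arrow is $(c+1)$--connected too. This completes the induction.
\end{proof}

\section{Relations to the generalized linking number and to $\alk$}\label{rel}

In this section $r=2$, the manifold $M$ is smooth, and $P_1$, $P_2$ are smooth closed manifolds. Fix a link map $*=(\phi_1,\phi_2)$. By \eqref{T2}, the homotopy fiber of $T_2L(P;M)\to\Map(P,M)$ over $*$ is the space $\Gamma$ of sections of a fibration over $P_1\times P_2$. The fiber of this fibration is $F=\hofib(M^2\setminus\Delta\to M^2)$, which is $(m-2)$--connected.

The generalized linking number map $\ell$ of \cite{KW,GM} is the composite of
\begin{equation}\label{toG}
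\hofib\bigl(L(P;M)\to\Map(P,M)\bigr)\to\Gamma
\end{equation}
with fiberwise stabilization and a Poincar\'e duality equivalence. By the Freudenthal theorem, stabilization is $(2m-3-p_1-p_2)$--connected on sections. So Theorem~\ref{main}(c) has the following consequence.

\begin{cor}\label{gm}
If $p_1,p_2\le m-3$, then $\ell$ has connectivity at least
$$\min(3m-2p_1-2p_2-4,\ 2m-p_1-p_2-3).$$
\end{cor}

This exceeds the bound $2(m-p_1-p_2)-3$ of \cite{GM} by $\min(m-1,p_1+p_2)$.

\begin{ex}
The constant in Theorem~\ref{main}(c) cannot be improved. Let $M=\R^m$ and let each $P_i$ consist of two points. Then $T_2L\simeq(S^{m-1})^4$, whose homology in degree $3m-3$ has rank four. The space $L$ is the complement of the subspace arrangement of a four-cycle, whose homology in that degree has rank three. So $L\to T_2L$ is not $(3m-3)$--connected.
\end{ex}

We now take the setting of \cite{CR}: all three manifolds are oriented, $M$ is connected, and $p_1+p_2+1=m$. Let $\NN$ be the component of $*$ in $\Map(P,M)$, and put $\Pi=\pi_1(\NN,*)$. Let $\mathcal B$ be the space of triples $(f,x_1,x_2)\in\NN\times P_1\times P_2$ with $f(x_1)=f(x_2)$. The homotopy fiber of $\mathcal B\to\NN$ is equivalent to the space $E$ of triples consisting of $x_1$, $x_2$ and a path from $\phi_1(x_1)$ to $\phi_2(x_2)$. So $\Pi$ acts on $\pi_0E$, with quotient $\pi_0\mathcal B$.

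A generic path $\gamma$ from $*$ to a link map passes through finitely many double points between the two components. Each has a sign and, together with the initial part of $\gamma$, determines a component of $E$. Let $\delta(\gamma)\in H_0(E)$ be the signed sum. The group $\Pi$ acts on $H_0(E)$ by the affine maps
\begin{equation}\label{aff}
v\mapsto g_*v+\delta(g).
\end{equation}
The subgroup $\Indet\subset H_0(\mathcal B)$ of \cite{CR} is the image of $\delta(\Pi)$, by \cite[Corollary 4.6]{CR}. The value of $\alk$ at the end of $\gamma$ is the image of $\delta(\gamma)$ in $H_0(\mathcal B)/\Indet$.

\begin{thm}\label{alk}
Let $p_1,p_2\ge2$. Then $\delta$ induces a bijection between the link homotopy classes of link maps in $\NN$ and the orbits of the action \eqref{aff}. If $\Pi$ acts trivially on $\pi_0E$, for example if $M$ is simply connected, then $\alk$ is a bijection from these classes to $H_0(\mathcal B)/\Indet$.
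\end{thm}

\begin{proof}
We have $p_i\le m-3$. By Theorem~\ref{main}(c), the map \eqref{toG} is $(m-2)$--connected, and so it is bijective on $\pi_0$. The group $\pi_{m-1}F$ over $(x_1,x_2)$ is free abelian on the homotopy classes of paths from $\phi_1(x_1)$ to $\phi_2(x_2)$. Since $\dim(P_1\times P_2)=m-1$, obstruction theory and Poincar\'e duality give
$$\pi_0\Gamma\cong H^{m-1}(P_1\times P_2;\pi_{m-1}F)\cong H_0(E).$$
The difference class of a generic homotopy is the pullback of the Thom class of the diagonal. It is therefore dual to $\delta$, up to an overall sign.

Link homotopy classes in $\NN$ are the $\Pi$--orbits on $\pi_0$ of the homotopy fiber, and concatenation of paths gives the action \eqref{aff}. If $\Pi$ acts trivially on $\pi_0E$, then $H_0(E)=H_0(\mathcal B)$ and the orbits are the cosets of $\Indet$.
\end{proof}

\begin{ex}
Let $P_1$ and $P_2$ be spheres of dimension at least two, let $\phi_1$ and $\phi_2$ be constant, and put $\pi=\pi_1M$. Then $H_0(E)=\Z[\pi]$. A loop of maps of one sphere can be made to miss the image of the other, so $\delta(\Pi)=0$. The link homotopy classes are thus the elements of $\Z[\pi]$ up to left and right multiplication by $\pi$, and $\alk$ is the augmentation. For $g\ne1$, the elements $0$ and $1-g$ give different classes with the same value of $\alk$.
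\end{ex}

\end{document}
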